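\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bs}{\boldsymbol}
\newcommand{\mcal}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Block preconditioners on arbitrary domains]{Block Preconditioners for the Divergence-Constrained Vector Laplacian on Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Block preconditioners for the vector Laplacian with a divergence constraint usually replace the Schur complement by a mass matrix. Under the no-slip condition this choice deteriorates in channels and porous media. We identify the Schur complement on every bounded open subset of $\R^n$. Up to constants depending only on $n$, it is the energy of an explicit weighted graph, obtained from one scalar problem on each dyadic scale. An arbitrary nonnegative Brinkman coefficient is allowed. For a conforming discretization on quasi-uniform meshes we obtain a block diagonal preconditioner made of graph Laplacians. Its condition number is bounded independently of the mesh size and of the geometry and topology of the domain, and the system is solved in nearly linear time. We also show that the inf-sup constant of any bounded domain is comparable to the square root of the spectral gap of its graph.
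\end{abstract}

\maketitle

\section{Introduction}

A vector Laplacian under a divergence constraint gives rise to a saddle point system. Chen, Wu, Zhong and Zhou \cite{CWZZ} studied this system in $\bs H_0(\mathrm{curl})$ on a convex polyhedron. They precondition the vector Laplacian by multigrid with point-wise smoothing, and they prove that the Schur complement is spectrally equivalent to a mass matrix. This yields a uniform block preconditioner with standard components. Our aim is a preconditioner of the same kind for the no-slip boundary condition, with no hypothesis on the shape of the domain.

Given $\tau\ge0$ and $\alpha\ge0$, the problem is to find $\bs u\in H_0^1(\Omega)^n$ and $p$ with
\[
-\Delta\bs u+\tau\bs u+\nabla p=\bs f,\qquad \div\bs u+\alpha p=0\qquad\text{in }\Omega .
\]
For $\alpha=0$ these are the Stokes ($\tau=0$) and Brinkman equations. For $\alpha>0$ they are a mixed form of the operator $-\Delta-\alpha^{-1}\nabla\div+\tau$. A finite element method produces the matrix
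\begin{equation}\label{system}
\mcal L_h=\begin{pmatrix}A&B^T\\ B&-\alpha M\end{pmatrix},
\end{equation}
where $B$ is the negative divergence and $M$ is the pressure mass matrix. The block $A$ consists of scalar problems, and graph Laplacian solvers handle it on any domain \cite{ST,BHV}. The difficulty lies in $BA^{-1}B^T$, whose continuous counterpart is the form
\begin{equation}\label{sdef}
s(p)=\sup_{\bs u\in H_0^1(\Omega)^n}\frac{(p,\div\bs u)^2}{\|\nabla\bs u\|^2+(\tau\bs u,\bs u)} .
\end{equation}
The standard preconditioner $\operatorname{diag}(A^{-1},M^{-1})$ \cite{SW} is only as good as the inf-sup constant of $\Omega$, and that constant already degenerates in a long channel \cite{CO}.

Substitutes for $M^{-1}$ are known in special situations. For constant $\tau$ on a fixed domain one adds an inverse Laplacian \cite{CC,MW}. Weighted Laplacians have been used for channels and slender domains \cite{MBF,SKKM}, and there are sharp estimates for regularly perforated domains \cite{Allaire,DFL}. Spectral coarse spaces are robust for rough Brinkman coefficients \cite{EGLW}, but their dimension depends on the coefficient. In porous media, pore networks have served as a model since \cite{Fatt}. On the analytic side, the inf-sup condition holds on John domains \cite{ADM}, the converse holds under a separation property \cite{JKK}, and weighted versions hold on general domains \cite{DMRT}. We know of no earlier two-sided description of $s$ on arbitrary domains, and of no solver for \eqref{system} whose cost is proved to be nearly linear uniformly in the geometry.

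We shall construct a partition of unity $\{\chi_\nu\}$ on $\Omega$ such that
\begin{equation}\label{intro:main}
c_n\,\mcal D(p)\le s(p)\le C_n\,\mcal D(p),\qquad
\mcal D(p)=\sum_\nu\min_{c\in\R}\int_\Omega\chi_\nu\,|p-c|^2 .
\end{equation}
This holds for every bounded open $\Omega\subset\R^n$, every bounded $\tau\ge0$ and every $p\in L^2(\Omega)$. The constants depend on $n$ alone (Theorem \ref{thm:main}). The form $\mcal D$ is the energy of a network in which each point $x$ is joined to the node $\nu$ with conductance $\chi_\nu(x)$. Roughly speaking, $x$ is joined to nodes on the smallest scale at which the surrounding obstacles have non-negligible capacity.

The estimate has two consequences. First, a mesh with $N$ elements determines a graph Laplacian $L$ with $O(N\log N)$ edges that replaces $BA^{-1}B^T$. The resulting preconditioner is uniform, and \eqref{system} can be solved to accuracy $\epsilon$ in $N(\log N)^{O(1)}\log(1/\epsilon)$ operations (Theorem \ref{thm:solver}). Second, we obtain a necessary and sufficient condition for the inf-sup condition on an arbitrary bounded domain (Corollary \ref{cor:infsup}).

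If Hardy's inequality holds with the distance to the boundary, then Whitney cubes and local solutions of the divergence equation suffice, in the spirit of \cite{DMRT}. In general there are obstacles of small capacity, which may enclose pockets where the pressure is arbitrarily large. A test field has to avoid them while keeping its divergence exactly. The main new tool is a cut-off with this property. We superpose flows along straight segments, as Bogovski\u{\i} does \cite{Bog}, and suppress the lines that pass through an obstacle. The X-ray transform \cite{Nat} and velocity averaging \cite{GLPS} each gain half a derivative, which together bring the field back to $H^1$. The local estimates are assembled by Lerner's stopping time argument \cite{Lerner}. The use of capacity to decide which obstacles are negligible is due to Maz'ya \cite{Mazya}.

Section 2 contains the discretization and the definition of the network. Section 3 proves \eqref{intro:main}. Section 4 computes the network and analyzes the preconditioner.

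\section{Discretization}

We introduce the spaces, reduce the discrete Schur complement to $s$, and then construct the network.

\subsection{Function Spaces and Finite Element Spaces}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded open set scaled to have diameter $1/2$, and let $0\le\tau\in L^\infty(\Omega)$. Functions given on $\Omega$ are extended by zero. Put $V=H_0^1(\Omega)$ and
\[
a(u,w)=(\nabla u,\nabla w)+(\tau u,w),\qquad \|u\|_a^2=a(u,u),
\]
with the same notation for vector fields. We write $\av f_D$ for the mean of $f$ over $D$, $KQ$ for the closed concentric dilate of a cube $Q$, and $\mcal M$ for the Hardy--Littlewood maximal operator. The constants in $\lesssim$ and $\eqsim$ never depend on $\Omega$, $\tau$, $\alpha$ or the mesh size.

In statements about finite elements, and only there, we assume the following. The set $\Omega$ is connected and is the interior of the union of a conforming simplicial mesh with $N\ge2$ elements. The largest element diameter is $h$, and each element contains a ball of radius $c_{\mcal T}h$; constants may depend on $c_{\mcal T}$. The coefficient $\tau$ is piecewise constant and $\tau\le h^{-2}$, so that the mesh resolves the Brinkman length. We use the linear Lagrange space $S_h\subset V$, the Lagrange space $\bs V_h\subset V^n$ of degree $n$, and the space $W_h$ of piecewise constants.

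\subsection{Discrete Formulation}
The matrices in \eqref{system} are those of $a$ on $\bs V_h$, of $-(\div\bs u,p)$ on $\bs V_h\times W_h$, and of the $L^2$ product on $W_h$. Let $[p]_f$ be the jump of $p\in W_h$ across an interior face $f$.

For $w\in V$ define $I_hw\in S_h$ by taking the mean of $w$ over $B(x,h)$ at each interior vertex $x$. A boundary vertex lies on a boundary face, where $w$ vanishes. Thus the Poincar\'e and trace inequalities on balls give, for an element $T$ with barycenter $x_T$,
\begin{equation}\label{Ih}
h^{-1}\|w-I_hw\|_T+\|\nabla I_hw\|_T\lesssim\|\nabla w\|_{B(x_T,3h)} .
\end{equation}

\begin{lemma}\label{lm:fortin}
For $p\in W_h$ we have $\sum_f h^n[p]_f^2\lesssim p^TBA^{-1}B^Tp\eqsim s(p)$.
\end{lemma}
\begin{proof}
The middle quantity is the supremum \eqref{sdef} taken over $\bs V_h$, so it is at most $s(p)$. The space $\bs V_h$ contains the face bubbles $b_f$. Given $\bs u\in V^n$, add multiples of them to $I_h\bs u$ so as to match the mean of $\bs u$ on every face. The result $\Pi_h\bs u$ satisfies $(p,\div\Pi_h\bs u)=(p,\div\bs u)$. By \eqref{Ih} and the trace inequality, $h^{-1}\|\bs u-\Pi_h\bs u\|+\|\nabla\Pi_h\bs u\|\lesssim\|\nabla\bs u\|$. Since $\tau\le h^{-2}$, we get $\|\Pi_h\bs u\|_a\lesssim\|\bs u\|_a$, and the equivalence follows. For the jumps, test with $\sum_fh[p]_fb_f\bs n_f$.
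\end{proof}

\subsection{Scalar Problems on Dyadic Scales}
For $j\ge0$ let $r_j=2^{-j}$ and $\lambda_j=r_j^{-2}$. The dyadic cubes of $\R^n$ with side $r_j$ have \emph{level} $j$. Define $\mcal R_jf\in V$ by
\[
a(\mcal R_jf,w)+\lambda_j(\mcal R_jf,w)=\lambda_j(f,w)\qquad\text{for all }w\in V,
\]
and let $\mcal R_j^0=\lambda_j(\lambda_j-\Delta)^{-1}$ on $\R^n$. The latter is convolution with $r_j^{-n}G(\cdot/r_j)$, where $G$ is positive and radially decreasing and has integral one. By the maximum principle, $0\le\mcal R_jf\le\mcal R_j^0f$ for $f\ge0$. For a cube $Q$ of level $j$ we set
\[
\psi_j=\mcal R_j1,\qquad v_j=1-\psi_j,\qquad E_j=\{v_j<1/2\},\qquad \gamma(Q)=\av{v_j}_Q .
\]
Then $0\le v_j\le1$, and $v_j=1$ outside $\Omega$. The number $\gamma(Q)$ measures the relative capacity of the obstacles near $Q$. We compare it with the local energy
\[
\mcal E_{Q,K}(w)=r_j^{2-n}\int_{KQ}\big(|\nabla w|^2+\tau w^2+r_j^{-2}(1-w)^2\big),\qquad w\in V .
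\]

\begin{lemma}\label{lm:scalar}
We have $v_{j+1}\le v_j$. If $Q$ has level $j$ and $K\ge3$, then, with constants depending on $n$ and $K$,
\begin{enumerate}
\item[(i)] $\av{v_j}_{KQ}\eqsim\gamma(Q)\eqsim\operatorname{ess\,inf}_{KQ}v_j$;
\item[(ii)] $v_j-v_{j+1}\gtrsim\gamma(Q)$ a.e.\ on $KQ\cap E_j$;
\item[(iii)] $\mcal E_{Q,K}(\psi_j)\lesssim\gamma(Q)$.
\end{enumerate}
Moreover, with a constant $C_*$ depending only on $n$,
\begin{enumerate}
\item[(iv)] $\gamma(Q)\le C_*\big(\mcal E_{Q,K}(w)^{1/2}+K^{-2}\big)$ for all $w\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\lambda_{j+1}=4\lambda_j$, the equation for $\psi_j$ reads $\psi_j=\mcal R_{j+1}(1-\frac34v_j)$. Hence
\begin{equation}\label{resolvent}
v_j-v_{j+1}=\tfrac34\mcal R_{j+1}v_j\ge0,\qquad v_j\ge\tfrac34\mcal R_{j+1}^0v_j .
\end{equation}
The second relation gives $v_j\gtrsim\av{v_j}_{KQ}$ on $KQ$, which implies (i).

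Choose $K'\ge K$ so that $\mcal R^0_{j+1}\one_{\R^n\setminus K'Q}\le1/4$ on $KQ$. On $KQ\cap E_j$ we then have $\mcal R_{j+1}\one_{K'Q}\ge\psi_{j+1}-1/4\ge1/4$. Now (ii) follows from \eqref{resolvent} and from (i) for $K'$.

Let $\varphi$ be a smooth cut-off equal to one on $KQ$ and supported in $2KQ$. Testing with $\varphi\psi_j$ gives
\[
\int\varphi\big(|\nabla\psi_j|^2+\tau\psi_j^2\big)=\lambda_j\int\varphi\psi_jv_j-\frac12\int(1-\psi_j^2)\Delta\varphi\lesssim r_j^{-2}\int_{2KQ}v_j .
\]
Together with $v_j^2\le v_j$ and (i), this proves (iii).

For (iv) we may truncate $w$ so that $0\le w\le1$. Write $r=r_j$ and $\mcal E=\mcal E_{Q,K}(w)$, and let $f=\mcal R_j\one_Q\ge0$. Then $\int f=\int_Q\psi_j\le r^n$ and $\|f\|_a^2\le r^{n-2}$. Take $\varphi\in C_c^\infty(KQ)$ with $0\le\varphi\le1$, $\varphi=1$ on $Q$, and $|\nabla\varphi|^2+|\Delta\varphi|\lesssim(Kr)^{-2}$. Testing the equation for $f$ with $w\varphi$ yields $\int_Qw\le\int_Q\psi_j+r^2a(f,w\varphi)$, and
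\[
a(f,w\varphi)=\int\varphi(\nabla f\cdot\nabla w+\tau fw)+\int(w-1)\nabla f\cdot\nabla\varphi-\int f\Delta\varphi
\lesssim r^{n-2}(\mcal E^{1/2}+K^{-2}).
\]
As $\av{1-w}_Q\le\mcal E^{1/2}$, we obtain (iv).
\end{proof}

If $\gamma(Q)\le1/4$, then $E_j$ covers at least half of $Q$. So (ii) provides $c_0=c_0(n)\in(0,1)$ with
\begin{equation}\label{decay}
\av{v_{j+1}}_Q\le(1-c_0)\,\gamma(Q)\qquad\text{whenever }\gamma(Q)\le1/4 .
\end{equation}

\subsection{The Network and a Hardy Inequality}
A threshold $\gamma_0=\gamma_0(n)\in(0,1/4]$ will be fixed in Lemma \ref{lm:osc}.

\begin{definition}
A dyadic cube $Q$ is \emph{free} if $\gamma(Q)\le\gamma_0$. Let $0<\gamma_1\le\gamma_0$. A \emph{marking} is a set of dyadic cubes that contains every cube which is not free, and whose members satisfy $\gamma(Q)\ge\gamma_1$. The \emph{canonical} marking consists of the cubes which are not free; for it $\gamma_1=\gamma_0$.
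\end{definition}

Fix a marking. Constants may depend on $\gamma_1$. No cube of level $0$ is free, because $|\Omega|\le1/4$. By Lemma \ref{lm:scalar}(iv), applied with $K$ large and $w=1$ on $KQ$, all sufficiently small cubes near a compact subset of $\Omega$ are unmarked.

Let $\phi(t)=(1-|t|)_+^2(1+2|t|)$. Its integer translates sum to one, and $\sqrt\phi$ is Lipschitz. For a grid point $y\in r_j\mathbb Z^n$ put $\phi_{j,y}(x)=\prod_k\phi((x_k-y_k)/r_j)$. A \emph{node} of level $j$ is a pair $\nu=(j,y)$ in which $y$ is a vertex of a marked cube of level $j$. On $\Omega$ define
\begin{equation}\label{chi}
\zeta_j=\sum_{\nu\text{ of level }j}\phi_\nu,\qquad
\chi_\nu=\phi_\nu\prod_{i>j}(1-\zeta_i)\quad\text{for }\nu\text{ of level }j .
\end{equation}
Note that $\zeta_j=1$ on the marked cubes of level $j$, and that $\zeta_j(x)>0$ implies $x\in3Q$ for one of them. We discard the nodes with $\chi_\nu\equiv0$, and define $\mcal D$ by \eqref{intro:main}.

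The next lemma is a variant of Hardy's inequality with a capacitary distance, compare \cite{Mazya,Mazya75}. Its proof compares the diffusion in $\Omega$ with the free one, and we claim no priority for it.

\begin{lemma}\label{lm:hardy}
The $\chi_\nu$ form a locally finite partition of unity on $\Omega$. The functions $\xi_\nu=\sqrt{\chi_\nu}$ are locally Lipschitz, and
\[
\int_\Omega u^2\sum_\nu|\nabla\xi_\nu|^2\lesssim\|u\|_a^2\qquad\text{for all }u\in C_c^\infty(\Omega).
\]
\end{lemma}
\begin{proof}
Let $\Xi_i$ be the vector of the functions $\xi_\nu$ obtained when only the levels up to $i$ are used in \eqref{chi}. It consists of $\sqrt{1-\zeta_i}\,\Xi_{i-1}$ and the $\sqrt{\phi_\nu}$ of level $i$. Since $\zeta_0=1$, induction gives $|\Xi_i|=1$. On each compact subset of $\Omega$ only finitely many levels contribute.

The function $1-\zeta_i$ is the sum of the remaining $\phi_{i,y}$, so its square root has Lipschitz constant $O(r_i^{-1})$. Using $\Xi_{i-1}\cdot\partial_k\Xi_{i-1}=0$, we get
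\[
|\nabla\Xi_i|^2\le|\nabla\Xi_{i-1}|^2+Cr_i^{-2}\one_{\{\zeta_i>0\}} .
\]
Thus $\sum_\nu|\nabla\xi_\nu|^2\lesssim\delta^{-2}$, where $\delta(x)=\min\{r_j:\zeta_j(x)>0\}$.

If $\delta(x)=r_j$, then $x\in3Q$ for a marked cube $Q$ of level $j$, and $|u(x)|\le\av{|u|}_Q+Cr_j\mcal M(\nabla u)(x)$. By the maximal theorem it therefore suffices to show, for $0\le u\in V$, that
\begin{equation}\label{hardy}
\sum_{Q\text{ marked}}r_Q^{n-2}\av u_Q^2\lesssim\|u\|_a^2 ,
\end{equation}
where $r_Q$ is the side of $Q$.

We have $\sum_j\lambda_jt^2/(t+\lambda_j)^2\lesssim t$ for $t\ge0$. The spectral theorem then gives
\[
\sum_j\lambda_j\big(\|u-\mcal R_ju\|^2+\|u-\mcal R_j^0u\|^2\big)\lesssim\|u\|_a^2 .
\]
The operator $\Gamma_j=\mcal R_j^0-\mcal R_j$ preserves positivity, has norm at most one on $L^2(\R^n)$, and satisfies $\Gamma_j1=v_j$. Writing $\Gamma_j\mcal R_j^0u=\Gamma_ju-\Gamma_j(u-\mcal R_j^0u)$, we find
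\begin{equation}\label{square}
\sum_j\lambda_j\|\Gamma_j\mcal R_j^0u\|^2\lesssim\|u\|_a^2 .
\end{equation}
Let $Q$ be marked of level $j$. Choose $K=K(n,\gamma_1)$ with $\mcal R_j^0\one_{\R^n\setminus KQ}\le\gamma_1/2$ on $Q$. Then $\Gamma_j\one_{KQ}\ge v_j-\gamma_1/2$ on $Q$, while $\mcal R_j^0u\gtrsim\av u_Q$ on $KQ$. Hence $\av{\Gamma_j\mcal R_j^0u}_Q\gtrsim\av u_Q$, and \eqref{hardy} follows from \eqref{square}.
\end{proof}

\section{Network Approximation of the Schur Complement}

In this section $\Omega$ is an arbitrary bounded open set. The upper bound in \eqref{intro:main} is immediate from Lemma \ref{lm:hardy}. The lower bound takes three steps.

\subsection{Upper Bound}
\begin{lemma}\label{lm:upper}
For $p\in L^2(\Omega)$ we have $s(p)\lesssim\mcal D(p)$.
\end{lemma}
\begin{proof}
Let $\bs u\in C_c^\infty(\Omega)^n$, and let $c_\nu$ be the minimizing constants in $\mcal D(p)$. Each $\div(\chi_\nu\bs u)$ has integral zero, so
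\[
(p,\div\bs u)=\sum_\nu\big(\xi_\nu(p-c_\nu),\ \xi_\nu\div\bs u+2\bs u\cdot\nabla\xi_\nu\big)\lesssim\mcal D(p)^{1/2}\|\bs u\|_a
\]
by the Cauchy--Schwarz inequality and Lemma \ref{lm:hardy}. Such fields are dense in $V^n$.
\end{proof}

\subsection{A Cut-off with Prescribed Divergence}
Let $B_k$ be the ball of radius $k$ about the origin and $\Sp$ the unit sphere. For a function $f(z,\theta)$ put
\[
\|f\|_*^2=\int_\Sp\|f(\cdot,\theta)\|_{H^{1/2}(B_3)}^2\,d\theta .
\]
Functions of $z$ alone are included. We write $f=f^0+O(\eps)$ if three conditions hold: $\|f\|_\infty\lesssim1$; the function $f^0$ has Lipschitz norm $\lesssim1$ in $z$, uniformly in $\theta$; and $\|f-f^0\|_*\lesssim\eps$.

The Gagliardo form of the norm shows that Lipschitz functions are multipliers and that
\[
\|f_1f_2\|_*\lesssim\|f_1\|_\infty\|f_2\|_*+\|f_2\|_\infty\|f_1\|_* .
\]
Such expansions may therefore be added, multiplied and integrated in $\theta$. When $f^0$ is constant, they may also be composed with a Lipschitz function.

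For a compactly supported function $\eta$ of bounded variation, let
\[
X_\eta f(z,\theta)=\int_\R\eta(t)f(z+t\theta,\theta)\,dt .
\]
This is a Fourier multiplier in $z$ with symbol bounded by $C(1+|\theta\cdot\xi|)^{-1}$. We have $\int_\Sp(1+|\theta\cdot\xi|)^{-2}d\theta\lesssim(1+|\xi|)^{-1}$. Plancherel's theorem, combined in the second case with the Cauchy--Schwarz inequality in $\theta$, gives the classical estimates \cite{Nat,GLPS}
\begin{equation}\label{xray}
\|X_\eta g\|_*\lesssim\|g\|_{L^2(\R^n)},\qquad
\Big\|\int_\Sp\theta\,X_\eta f\,d\theta\Big\|_{H^1(\R^n)}\lesssim\|f\|_* .
\end{equation}
Here $g$ is independent of $\theta$, and $f$ vanishes for $z\notin B_2$.

\begin{lemma}\label{lm:cutoff}
There are $\eps_0=\eps_0(n)>0$ and a linear map $g^0\mapsto\bs u^0$, from $C_c^\infty(B_1)$ to smooth vector fields vanishing outside $B_2$, with $\|\bs u^0\|_{C^1}\lesssim\|g^0\|_{C^1}$ and the following property.

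Let $\|b\|_{H^1(B_3)}\le\eps\le\eps_0$. Then $b$ determines a function $\omega:B_3\to[0,1]$ with $\omega=1+O(\eps)$. If $g=g^0+O(\eps)$ has integral zero and vanishes outside $B_1\cap\{\omega>0\}$, then there is $\bs u\in H^1(\R^n)^n$, vanishing outside $B_2$, such that
\[
\div\bs u=g,\qquad \bs u=0\ \text{ a.e.\ on }\{b\ge1\},\qquad \|\bs u\|_\infty\lesssim1,\qquad\|\bs u-\bs u^0\|_{H^1}\lesssim\eps .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: a weight on lines.} Multiplying $b$ by a cut-off, we obtain $\tilde b\in H_0^1(B_3)$ with $\tilde b=b$ on $B_2$ and $\|\nabla\tilde b\|\lesssim\eps$. Define
\[
w(z,\theta)=\Big(1-\int_\R|\nabla\tilde b|(z+t\theta)\,dt\Big)_+ .
\]
This weight depends only on the unoriented line through $z$ with direction $\theta$. We write $w[z,y]$ for its value on the line through $z$ and $y$. By \eqref{xray}, $w=1+O(\eps)$. Since $\tilde b$ is absolutely continuous on almost every line,
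\begin{equation}\label{blocked}
w(z,\theta)=0\qquad\text{for a.e.\ }(z,\theta)\text{ with }\tilde b(z)\ge1 .
\end{equation}
Let $X=X_\eta$ with $\eta(t)=\frac12|t|^{n-1}\one_{[-6,6]}(t)$. For bounded $H$ vanishing outside $B_2$ and $z\in B_3$, polar coordinates give $\int_\Sp XH\,d\theta=\int H$ and
\[
\mcal NH(z):=\int_\Sp(1-w)XH\,d\theta=\int(1-w[z,y])H(y)\,dy .
\]
The kernel of $\mcal N$ is symmetric and takes values in $[0,1]$.

\emph{Step 2: the cut-offs.} Fix $\rho^0\in C_c^\infty(B_2)$ with $0\le\rho^0\le1$ and $\rho^0=1$ on $B_1$. Let $m_0=\int\rho^0$ and $q=\mcal N\rho^0/m_0$, so that $q=O(\eps)$. With $\Theta(t)=\min\{1,(2-t)_+\}$, set
\[
\omega=\Theta(40q),\qquad\rho=\rho^0\,\Theta(20q),\qquad m=\int\rho .
\]
Then $\omega=1+O(\eps)$ and $\rho=\rho^0+O(\eps)$. Also $|m-m_0|\lesssim\eps$, so $m\ge m_0/2$ for small $\eps_0$. We have $\rho=1$ on $B_1\cap\{\omega>0\}$, and hence $\rho g=g$. On $\{\rho>0\}$ we have $0\le\mcal N\rho\le m_0q\le m_0/10$.

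\emph{Step 3: matching the divergence.} Consider in $L^\infty(\{\rho>0\})$ the equation
\[
m\,y-y\,\mcal N\rho+\mcal N(\rho y)=g
\]
for the unknown function $y$. The last two terms on the left define an operator of norm at most $m_0/5\le2m/5$. So there is a solution, and $\|y\|_\infty\lesssim1$. The function $H=\rho y$, extended by zero, satisfies
\begin{equation}\label{Heq}
H\,(m-\mcal N\rho)+\rho\,\mcal NH=g\qquad\text{on }B_3 .
\end{equation}
Integrating and using the symmetry of $\mcal N$, we obtain $m\int H=\int g=0$. Now define
\[
k=w\,(H\,X\rho-\rho\,XH),\qquad
\bs u(z)=\int_\Sp\theta\int_{-\infty}^0k(z+t\theta,\theta)\,dt\,d\theta .
\]
The function $k$ is bounded and vanishes for $z\notin B_2$. By \eqref{Heq} and $\int H=0$, we have $\int_\Sp k\,d\theta=g$. The integral of $k$ along a line with direction $\theta$ is zero, because $w$ is constant on the line and the remaining double integral is antisymmetric.

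It follows that the inner integral in $\bs u$ vanishes outside the convex set $B_2$. Its derivative in the direction $\theta$ is $k$, so $\div\bs u=g$. It also contains the factor $w(z,\theta)$, so $\bs u=0$ a.e.\ on $\{b\ge1\}$ by \eqref{blocked}. Clearly $\|\bs u\|_\infty\lesssim1$.

\emph{Step 4: regularity.} Put $H^0=g^0/m_0$ and $k^0=H^0X\rho^0-\rho^0XH^0$. Define $\bs u^0$ from $k^0$ by the formula for $\bs u$. It is smooth, vanishes outside $B_2$, and depends linearly on $g^0$.

By \eqref{Heq}, $|mH-g|\lesssim q$, so $\|H-H^0\|_{L^2}\lesssim\eps$. The first estimate in \eqref{xray} gives $XH=XH^0+O(\eps)$ and $X\rho=X\rho^0+O(\eps)$. Therefore $\mcal NH=O(\eps)$ and $\mcal N\rho=O(\eps)$. Rewriting \eqref{Heq} as
\[
H=\frac{g-\rho\,\mcal NH}{\max\{m-\mcal N\rho,\ m_0/4\}},
\]
we conclude that $H=H^0+O(\eps)$, and then that $k=k^0+O(\eps)$. On $B_3$ the inner integral defining $\bs u$ is $X_\eta k$ with $\eta=\one_{[-6,0]}$. The second estimate in \eqref{xray} thus gives $\|\bs u-\bs u^0\|_{H^1}\lesssim\eps$.
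\end{proof}

\subsection{Oscillation on a Free Cube}
Fix $p\in L^2(\Omega)$. Let $\bs U\in V^n$ solve $a(\bs U,\bs u)=(p,\div\bs u)$ for all $\bs u\in V^n$, and put $e=(|\nabla\bs U|^2+\tau|\bs U|^2)^{1/2}$. Then $\|e\|^2=s(p)$. For a cube $R$ of level $j$, let $R^*=48\sqrt n\,R$ and
\[
\beta'_R=\av{e^{3/2}}_{R^*}^{2/3},\qquad
\beta''_R=\Big(\frac{\gamma(R)}{|R|}\int_{R^*\cap E_j}e^2\Big)^{1/2},\qquad
\beta_R=\beta'_R+\beta''_R .
\]
Let $e_*=(\mcal Me^{3/2})^{2/3}$, so that $\|e_*\|\lesssim\|e\|$. We shall use the two bounds
\begin{equation}\label{beta}
\beta_R'\lesssim e_*\ \text{ on }7R,\qquad
\sum_R|R|(\beta''_R)^2\lesssim\sum_j\int(v_j-v_{j+1})e^2\le\|e\|^2 .
\end{equation}
The second one follows from Lemma \ref{lm:scalar}(ii). The factor $\gamma(R)$ and the set $E_j$ in $\beta_R''$ are what prevent a logarithmic loss. Set $\kappa=2^{-n-3}c_0$, with $c_0$ from \eqref{decay}.

\begin{lemma}\label{lm:osc}
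There are $\gamma_0\in(0,1/4]$ and $C_1$, depending only on $n$, such that each cube $R$ with $\gamma(R)\le\gamma_0$ has a number $P_R$ for which
\[
Z_R=\{x\in7R:\ |p(x)-P_R|>C_1\beta_R\}\qquad\text{satisfies}\qquad|Z_R|\le\kappa|R| .
\]
\end{lemma}
\begin{proof}
Rescale so that $R$ has side one, and drop the indices $j$ and $R$ from $\psi_j$, $v_j$, $E_j$, $\gamma(R)$ and the $\beta$'s. Put
\[
\sigma=|\nabla\psi|^2+\tau\psi^2,\qquad b=\min\{1,(4v-1)_+\} .
\]
Then $b=1$ outside $E$. By Lemma \ref{lm:scalar}, $\int_{R^*}(v+\sigma)\lesssim\gamma$.

\emph{Step 1: good points.} For $x\in7R$ and $i\ge0$, let $D_i$ be the ball about $x$ of radius $s_i=2^{2-i}\sqrt n$. Let $D_{-1}$ be the ball of radius $s_{-1}=8\sqrt n$ about the center of $R$. Then $D_{i+1}\subset D_i$ and $3D_i\subset R^*$. Fix a probability density $\varphi\in C_c^\infty(B_1)$, and let $\varphi_i$ be the corresponding density on $D_i$.

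After $D_i$ is rescaled to $B_1$, Lemma \ref{lm:cutoff} assigns a smooth field to $\varphi_{i+1}-\varphi_i$. Scaling back, we get a field $\bs u_i^0$ supported in the closure of $2D_i$, with $|\nabla\bs u_i^0|\lesssim s_i^{-n}$. For $i\ge0$ it has the form $s_i^{1-n}\bs u^0((\cdot-x)/s_i)$ with one fixed $\bs u^0$. Thus
\[
t_l(x)=\sum_{i=0}^l(\nabla\bs U,\nabla\bs u_i^0)
\]
is the convolution of $\one_{R^*}\nabla\bs U$ with a sum of dyadic dilates of a smooth, compactly supported kernel of mean zero. By Mikhlin's theorem and Fatou's lemma, $t_*=\liminf_l|t_l|$ satisfies $\|t_*\|_{L^{3/2}(7R)}\lesssim\beta'$.

By the weak type bound for $\mcal M$, there is $\Lambda=\Lambda(n)$ such that the following holds outside a subset of $7R$ of measure at most $\kappa$. The point $x$ is a Lebesgue point of $p$, we have $t_*(x)\le\Lambda\beta'$, and for all $i\ge-1$
\begin{equation}\label{good}
\av{v+\sigma}_{3D_i}\le\Lambda\gamma,\qquad
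\av{e^{3/2}}_{3D_i}^{2/3}\le\Lambda\beta',\qquad
\gamma\av{e^2\one_E}_{3D_i}\le\Lambda(\beta'')^2 .
\end{equation}
Fix such an $x$. We now choose $\gamma_0$ so that $\Lambda\gamma_0$ is small, in terms of $n$ only.

\emph{Step 2: test fields.} By \eqref{good}, $b$ vanishes on at least half of $3D_i$. By Poincar\'e's inequality, after $3D_i$ is rescaled to $B_3$, the $H^1$ norm of $b$ is at most
\[
\eps_i=C2^{-i}(\Lambda\gamma)^{1/2}\le\eps_0 .
\]
In particular $|3D_i\setminus E|\lesssim\eps_i^2s_i^n$. Let $\omega_i$ be the cut-off of Lemma \ref{lm:cutoff} on $3D_i$. Define probability densities by
\[
\mu_{-1}=\frac{\varphi_{-1}\omega_{-1}}{\int\varphi_{-1}\omega_{-1}},\qquad
\mu_i=\frac{\varphi_i\omega_i\omega_{i-1}}{\int\varphi_i\omega_i\omega_{i-1}}\quad(i\ge0).
\]
The denominators differ from one by at most $C\eps_i\le1/2$. The density $\mu_{-1}$ does not depend on $x$, and we put $P_R=\int p\mu_{-1}$. Since $\mu_i\lesssim s_i^{-n}\one_{D_i}$, we have $\int p\mu_i\to p(x)$.

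The difference $\mu_{i+1}-\mu_i$ has integral zero and vanishes outside $D_i\cap\{\omega_i>0\}$. After rescaling it equals $\varphi_{i+1}-\varphi_i+O(\eps_i)$. Lemma \ref{lm:cutoff} therefore gives $\bs u_i\in H^1(\R^n)^n$, vanishing a.e.\ outside $2D_i\cap E$, with
\[
\div\bs u_i=\mu_{i+1}-\mu_i,\qquad|\bs u_i|\lesssim s_i^{1-n},\qquad\|\nabla(\bs u_i-\bs u_i^0)\|\lesssim\eps_is_i^{-n/2}.
\]
As $\psi>1/2$ on $E$, we have $|\bs u_i|\lesssim s_i^{1-n}\psi$. An $H^1(\R^n)$ function dominated by an element of $H_0^1(\Omega)$ belongs to $H_0^1(\Omega)$, so $\bs u_i\in V^n$. The same bound and \eqref{good} give
\[
\int\tau|\bs u_i|^2\lesssim s_i^{2-2n}\int_{3D_i}\sigma\lesssim\eps_i^2s_i^{-n}.
\]

\emph{Step 3: summation.} We have $\int p(\mu_{i+1}-\mu_i)=a(\bs U,\bs u_i)$, and $\nabla\bs u_i=0$ a.e.\ outside $E$. Hence
\begin{multline*}
\int p(\mu_{i+1}-\mu_i)-(\nabla\bs U,\nabla\bs u_i^0)\\
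=\int_E\big(\nabla\bs U:\nabla(\bs u_i-\bs u_i^0)+\tau\bs U\cdot\bs u_i\big)-\int_{3D_i\setminus E}\nabla\bs U:\nabla\bs u_i^0 .
\end{multline*}
By H\"older's inequality and \eqref{good}, the modulus of the right side is at most a constant times
\[
\eps_i\av{e^2\one_E}_{3D_i}^{1/2}+\eps_i^{2/3}\av{e^{3/2}}_{3D_i}^{2/3}\lesssim2^{-i}\beta''+2^{-2i/3}\beta' .
\]
Also $|(\nabla\bs U,\nabla\bs u_{-1}^0)|\lesssim\beta'$. Summing over $-1\le i\le l$ and taking the lower limit in $l$, we obtain $|p(x)-P_R|\lesssim t_*(x)+\beta\lesssim\beta$.
\end{proof}

\subsection{Lower Bound}
\begin{lemma}\label{lm:lower}
For $p\in L^2(\Omega)$ we have $\mcal D(p)\lesssim s(p)$.
\end{lemma}
\begin{proof}
\emph{Step 1: a sparse family.} We define a family $\mcal S$ of free cubes. It contains every free cube whose parent is not free. For $S\in\mcal S$, consider the maximal dyadic cubes $R\subsetneq S$ with $|R\cap Z_S|>2^{-n-2}|R|$. If such an $R$ and all cubes between $R$ and $S$ are free, we call $R$ a \emph{successor} of $S$ and add it to $\mcal S$. The successors of $S$ have total measure at most $2^{n+2}\kappa|S|=c_0|S|/2$.

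Let $S$ have level $j$. A cube $R\subsetneq S$ that is not free satisfies $\av{v_{j+1}}_R\ge\gamma(R)>\gamma_0$. By \eqref{decay}, these cubes cover a set of measure at most $(1-c_0)|S|$.

Every smaller member of $\mcal S$ inside $S$ lies in a successor of $S$ or in one of these cubes. Removing both kinds of cubes from $S$ thus leaves pairwise disjoint sets $Y_S\subset S$ with $|Y_S|\ge c_0|S|/2$. In particular, almost every point lies in only finitely many members of $\mcal S$, since $\sum_{S\subset Q}|S|\lesssim|Q|$ for each cube $Q$ of level $0$.

Let $\Sigma=\sum_{S\in\mcal S}\beta_S\one_S$. For $f\ge0$,
\[
(\Sigma,f)\lesssim\sum_S\beta_S\int_{Y_S}\mcal Mf\le\Big(\sum_S\beta_S^2|Y_S|\Big)^{1/2}\|\mcal Mf\| .
\]
By \eqref{beta}, $\sum_S\beta_S^2|Y_S|\lesssim\|e_*\|^2+\|e\|^2$. Therefore $\|\Sigma\|\lesssim\|e\|$.

\emph{Step 2: a point-wise bound.} Let $R\ni x$, and suppose that $R$ and all smaller dyadic cubes containing $x$ are free. We claim that, for almost every such $x$,
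\begin{equation}\label{pointwise}
|p(x)-P_R|\lesssim\beta_R+\Sigma(x).
\end{equation}
Let $S_0$ be the smallest member of $\mcal S$ containing $R$. All cubes from $S_0$ down to $x$ are free. Let $S_0\supset S_1\supset\dots\supset S_l$ be the maximal chain of successors containing $x$.

By the maximality in the definition of successors, $Z_{S_i}$ covers at most a quarter of $S_{i+1}$, and $Z_{S_0}$ covers at most a quarter of $R$. So $S_{i+1}$ contains a point outside $Z_{S_i}\cup Z_{S_{i+1}}$, and similarly for $R$. This gives
\[
|P_{S_i}-P_{S_{i+1}}|\le C_1(\beta_{S_i}+\beta_{S_{i+1}}),\qquad|P_R-P_{S_0}|\le C_1(\beta_R+\beta_{S_0}).
\]
Finally, $Z_{S_l}$ has density at most $2^{-n-2}$ in all dyadic subcubes of $S_l$ containing $x$. By Lebesgue's theorem we may assume $x\notin Z_{S_l}$, and \eqref{pointwise} follows.

\emph{Step 3: conclusion.} Let $\nu$ have level $j$. If $\chi_\nu(x)>0$, then $\zeta_i(x)<1$ for all $i>j$. Hence the cubes of these levels containing $x$ are unmarked, and so they are free. Denote the one of level $j+1$ by $R(x)$, and fix one such cube $R_\nu$ for each $\nu$. Then
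\begin{equation}\label{support}
R(x)\subset\operatorname{supp}\phi_\nu\subset7R_\nu .
\end{equation}
As $\kappa<1/2$, the cube $R(x)$ contains a point outside $Z_{R(x)}\cup Z_{R_\nu}$. With \eqref{pointwise} and \eqref{beta} we get
\[
|p(x)-P_{R_\nu}|\lesssim\Sigma(x)+e_*(x)+\beta''_{R(x)}+\beta''_{R_\nu}.
\]
Square this, multiply by $\chi_\nu$, integrate, and sum over $\nu$. For the first two terms use $\sum_\nu\chi_\nu=1$. In the last two terms each cube occurs for boundedly many nodes. Thus
\[
\mcal D(p)\lesssim\|\Sigma\|^2+\|e_*\|^2+\sum_R|R|(\beta''_R)^2\lesssim\|e\|^2=s(p).\qedhere
\]
\end{proof}

\subsection{Results}
Lemmas \ref{lm:upper} and \ref{lm:lower} prove the main estimate.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $\Omega\subset\R^n$ be bounded and open, and let $0\le\tau\in L^\infty(\Omega)$. For every marking and every $p\in L^2(\Omega)$,
\[
\sup_{\bs u\in H_0^1(\Omega)^n}\frac{(p,\div\bs u)^2}{\|\nabla\bs u\|^2+(\tau\bs u,\bs u)}\ \eqsim\ \sum_\nu\min_{c\in\R}\int_\Omega\chi_\nu|p-c|^2 .
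\]
The constants depend only on $n$ and $\gamma_1$. For the canonical marking they depend only on $n$.
\end{theorem}

In particular, $s(\Theta\circ p)\le C_n\,s(p)$ for every $1$-Lipschitz function $\Theta$ on $\R$, whatever the domain. We next characterize the inf-sup constant. Take $\tau=0$ and the canonical marking, and give the nodes the masses $m_\nu=\int_\Omega\chi_\nu$ and the conductances $w_{\nu\mu}=\int_\Omega\chi_\nu\chi_\mu$.

\begin{corollary}\label{cor:infsup}
For every bounded open set $\Omega$, with constants depending only on $n$,
\[
\Big(\inf_{p\in L_0^2(\Omega)}\ \sup_{\bs u\in H_0^1(\Omega)^n}\frac{(p,\div\bs u)}{\|p\|\,\|\nabla\bs u\|}\Big)^2
\ \eqsim\ \inf_c\ \frac{\frac12\sum_{\nu,\mu}w_{\nu\mu}(c_\nu-c_\mu)^2}{\sum_\nu m_\nu c_\nu^2},
\]
where $c\ne0$ ranges over $\ell^2(m)$ with $\sum_\nu m_\nu c_\nu=0$. Thus $\div:H_0^1(\Omega)^n\to L_0^2(\Omega)$ is onto if and only if this graph has a positive spectral gap.
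\end{corollary}
\begin{proof}
The map $\Phi c=\sum_\nu c_\nu\chi_\nu$ is a contraction from $\ell^2(m)$ to $L^2(\Omega)$, with adjoint $(\Phi^*p)_\nu=(p,\chi_\nu)/m_\nu$. Both maps preserve constants, and hence both preserve mean zero. Expanding the squares gives
\[
\mcal D(p)=\|p\|^2-\|\Phi^*p\|_{\ell^2(m)}^2,\qquad
\tfrac12\sum_{\nu,\mu}w_{\nu\mu}(c_\nu-c_\mu)^2=\|c\|_{\ell^2(m)}^2-\|\Phi c\|^2 .
\]
On the subspaces of mean zero, $\Phi$ and $\Phi^*$ have the same norm. So the spectral gap equals $\inf_{p\in L_0^2}\mcal D(p)/\|p\|^2$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Uniform Preconditioner}

We return to the finite element setting of Section 2.1, and we count exact arithmetic operations. The following result of Kyng and Sachdeva \cite[Theorem 3.1]{KS} is used. Let a graph Laplacian, possibly with a nonnegative diagonal added, have $m\le N^{O(1)}$ nonzero entries. Then one can compute, in expected time $m(\log N)^{O(1)}$, a Cholesky factorization of the same expected size that is spectrally equivalent to it within an absolute constant. The failure probability is at most $N^{-c}$, for any fixed $c$. (A diagonal term is handled by adding a grounded vertex.)

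This applies to Lagrange discretizations of $a$, as in \cite{BHV}. Indeed, an element stiffness matrix is equivalent to $h^{n-2}$ times the Laplacian of the complete graph on the degrees of freedom of the element, and an element mass matrix is equivalent to $h^nI$.

\subsection{Computing the Network}
Fix $K\ge7$ and $\mcal E_0>0$, depending only on $n$, with $C_*(\mcal E_0^{1/2}+K^{-2})\le\gamma_0$. Let $J$ be the first level with $K^nr_J^2\le\mcal E_0h^2$. Then $r_J\eqsim h$, and $J\lesssim\log N$ because $\Omega$ is connected. Let $\mcal E_Q^h$ be the functional $\mcal E_{Q,K}$ with its domain of integration enlarged by the elements that meet $KQ$. We mark cubes as follows.
\begin{enumerate}
\item A cube that does not meet $\Omega$ is marked.
\item For any other cube $Q$ of level $j<J$, compute $w_Q\in S_h$ with $\mcal E_Q^h(w_Q)\le\min_{S_h}\mcal E_Q^h+\mcal E_0/2$. Mark $Q$ if $\mcal E_Q^h(w_Q)>\mcal E_0$.
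\item A cube $Q$ of level $j\ge J$ is marked if $KQ\not\subset\Omega$.
\end{enumerate}

\begin{lemma}\label{lm:marking}
These rules define a marking, with $\gamma_1$ depending only on $n$ and $c_{\mcal T}$. The functions $\chi_\nu$ of level less than $J$ involve only the levels up to $J$.
\end{lemma}
\begin{proof}
Let $Q$ be unmarked. If $j<J$, then $\mcal E_{Q,K}(w_Q)\le\mcal E_0$. If $j\ge J$, a function $w\in V$ equal to one on $KQ$ has $\mcal E_{Q,K}(w)\le K^nr_J^2h^{-2}\le\mcal E_0$. In both cases $Q$ is free by Lemma \ref{lm:scalar}(iv).

A cube marked by rule (1) has $\gamma(Q)=1$. Under rule (2) we have $r_j\gtrsim h$. Then \eqref{Ih}, the bound $\tau\le h^{-2}$ and Lemma \ref{lm:scalar}(iii) give
\[
\mcal E_0/2\le\mcal E_Q^h(I_h\psi_j)\lesssim\gamma(Q).
\]
Under rule (3), if $Q$ meets $\Omega$, then $KQ$ meets a boundary face. Since $r_j\lesssim h$, the cube $(K+2)Q$ contains a piece of that face which is similar to it and has diameter $\eqsim r_j$. On this piece $v_j=1$. The trace inequality gives $1\lesssim\mcal E_{Q,K+2}(\psi_j)\lesssim\gamma(Q)$.

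Finally, suppose $\zeta_i(x)>0$ with $i>J$. Then $x$ is within maximum-norm distance $(K+3)r_i/2\le(K-1)r_J/2$ of $\R^n\setminus\Omega$. So the cube of level $J$ containing $x$ is marked, and $1-\zeta_J(x)=0$. The factors with $i>J$ in \eqref{chi} can therefore be omitted.
\end{proof}

Let $L$ be the Laplacian of the graph whose vertices are the elements and the nodes of level less than $J$, with energy
\begin{equation}\label{graph}
\sum_{T}\ \sum_{\nu\text{ of level}<J}\Big(\int_T\chi_\nu\Big)(p_T-c_\nu)^2+\sum_fh^n[p]_f^2 .
\end{equation}
Each element is joined to $O(J)$ nodes. Let $\mcal D_h(p)$ be the minimum of \eqref{graph} over $c$.

\begin{lemma}\label{lm:discrete}
For $p\in W_h$ we have $\mcal D_h(p)\eqsim p^TBA^{-1}B^Tp$.
\end{lemma}
\begin{proof}
Lemma \ref{lm:fortin} and Theorem \ref{thm:main} give $\mcal D_h(p)\lesssim s(p)$. It remains to show $\mcal D(p)\lesssim\mcal D_h(p)$.

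Let $\nu$ have level at least $J$. The cube $R_\nu$ in \eqref{support} is unmarked, so $\operatorname{supp}\phi_\nu\subset KR_\nu\subset\Omega$. The elements that meet the interior of this support are $O(1)$ in number, and they are connected through faces. Take for $c_\nu$ the value of $p$ on one of them. For almost every $x$ in the support,
\[
|p(x)-c_\nu|^2\lesssim\sum_{\operatorname{dist}(x,f)\le Ch}[p]_f^2 .
\]
Since $\sum_\nu\chi_\nu=1$, these nodes together contribute at most $C\sum_fh^n[p]_f^2$ to $\mcal D(p)$. The other nodes give the first term of $\mcal D_h(p)$.
\end{proof}

\subsection{Block Diagonal Preconditioner}
Let $L_\alpha=L+\operatorname{diag}(\alpha M,0)$, and let $Z$ be the restriction to the element unknowns. Denote by $\tilde A$ and $\tilde L_\alpha$ the approximate factorizations of $A$ and $L_\alpha$. We define
\[
\mcal P_h=\begin{pmatrix}\tilde A^{-1}&0\\0&Z\tilde L_\alpha^{-1}Z^T\end{pmatrix}.
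\]
For $\alpha=0$, pressures are taken modulo constants and $\tilde L_0^{-1}$ is the pseudo-inverse.

\begin{theorem}\label{thm:solver}
Let $\alpha\ge0$. The preconditioner $\mcal P_h$ can be constructed and applied in an expected number $N(\log N)^{O(1)}$ of operations. With probability at least $1-1/N$, the eigenvalues of $\mcal P_h\mcal L_h$ lie in $[-C,-c]\cup[c,C]$, where $c,C>0$ depend only on $n$ and $c_{\mcal T}$. In that event, MINRES reduces the error in the norm $(\|\bs u\|_a^2+s(p)+\alpha\|p\|^2)^{1/2}$ by a factor $\epsilon\le1/2$ in $O(\log(1/\epsilon))$ steps.
\end{theorem}
\begin{proof}
In rule (2) the zero function has energy $O(1)$. So $O(1)$ preconditioned conjugate gradient steps reach the required accuracy. On each of the $J$ levels, an element belongs to $O(1)$ local problems. Rule (3) is needed only on level $J$, where it is a local test.

An element meets $O(1)$ cubes of level $J$. On each of them, the functions $\chi_\nu$ in \eqref{graph} are polynomials of degree $O(J)$. Hence the $O(NJ)$ weights of $L$ can be computed exactly in $NJ^{O(1)}$ operations. This proves the cost bound. A union bound over the $O(NJ)$ factorizations gives the probability.

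The matrix $ZL_\alpha^{-1}Z^T$ is the inverse of the matrix of $\mcal D_h(p)+\alpha\|p\|^2$. By Lemma \ref{lm:discrete}, $\mcal P_h^{-1}$ is therefore spectrally equivalent to $\operatorname{diag}(A,BA^{-1}B^T+\alpha M)$. Symmetric scaling by the latter matrix transforms $\mcal L_h$ into
\[
\begin{pmatrix}I&Y^T\\Y&YY^T-I\end{pmatrix},\qquad Y=(BA^{-1}B^T+\alpha M)^{-1/2}BA^{-1/2},\quad\|Y\|\le1 .
\]
The singular value decomposition of $Y$ splits this matrix into entries $\pm1$ and $2\times2$ blocks with determinant $-1$ and trace in $[0,1]$. All its eigenvalues thus have modulus between $(\sqrt5-1)/2$ and $(\sqrt5+1)/2$. Spectral equivalence preserves such bounds up to constants. The last assertion is the standard MINRES estimate \cite{SW}, combined with Lemma \ref{lm:fortin}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} describes the Schur complement of any conforming pair that has a Fortin operator bounded in $\|\cdot\|_a$. The algorithm and its cost are established here for the pair and the quasi-uniform meshes of Section 2.1. We have made no attempt to optimize $\gamma_0$, and we report no numerical experiments. A practical choice of the threshold remains to be studied.
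\end{remark}

\end{document}
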